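\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\sA}{{\mathcal A}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\sW}{{\mathcal W}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\sY}{{\mathcal Y}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\ff}{{\mathfrak f}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\ov}{\overline}
\newcommand{\tm}{{\rm t}}
\newcommand{\nr}{{\rm nr}}
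\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\slp}{sl}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Char}{char}
\DeclareMathOperator{\Fil}{fil}

\begin{document}
\title{Tame class field theory of higher rank over local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}\emph{Abstract.}
Let $X$ be a variety of any dimension with semistable reduction over a $p$-adic field of
ramification index $e$. We show that all the wild ramification of an $\ell$-adic or
mod-$\ell$ local system of rank $n < (p-1)/e$ on $X$ comes from characters of the ground
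field and its tame extensions. The bound is sharp. We deduce that the wild inertia action
on the fibers does not depend on the point, a higher rank form of the finiteness theorem
of Grothendieck and Yoshida, and, for curves with good reduction, a Langlands
correspondence in this range of ranks.
\end{quote}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:Intro}

\subsection{Background}
Let $X$ be a smooth geometrically connected variety over a local field $k$ of residue
characteristic $p$. The class field theory of $X$ was developed by Bloch \cite{Bloch},
Saito \cite{Saito}, Jannsen-Saito \cite{JS} and Forr\'e \cite{Forre} for projective $X$,
and by Gupta-Krishna-Rathore \cite{GKR} for open subschemes of smooth projective
varieties. It is a theory of tame local systems of rank one. One of its basic results,
due to Grothendieck and Yoshida \cite{Yoshida-fin} in the projective case, says that the
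geometric part of the abelian tame fundamental group is the sum of a finite group and
$\widehat{\Z}^r$ \cite[Thm.~1.1]{GKR}. This paper is about local systems of higher rank.

One would like to describe such local systems on the special fiber of a model of $X$,
where the Langlands correspondence is available. What prevents this is wild ramification
along the special fiber. The group $GL_n(\ov{\Q}_\ell)$ contains arbitrarily large
$p$-groups, however small $n$ is, so Grothendieck's specialization theorem for
prime-to-$p$ covers does not apply.

In rank one, the difficulty disappears when $k$ is a $p$-adic field of absolute
ramification index $e<p-1$. This was shown by Kato-Saito \cite{KS} in the case of good
reduction and by Yoshida \cite[Thm.~4.1]{Yoshida-mod} for semistable curves. The reason
is Raynaud's theorem on finite flat group schemes \cite{Raynaud-74}, applied to the
torsion of the Jacobian. See \cite{GH} for what happens when $e$ is large. There is no
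Jacobian in higher rank. The closest non-abelian results that we know are the good
reduction criteria of Raynaud \cite{Raynaud-99}, Obus \cite{Obus} and Phillips
\cite{Phillips}. They concern groups with cyclic Sylow $p$-subgroups, and three-point
covers of the projective line or one-point covers of an elliptic curve with good
reduction. Litt \cite{Litt} proved finiteness theorems for local systems of any rank,
but over finitely generated ground fields.

We shall prove the analogue of the theorems of Kato-Saito and Yoshida in every rank $n$
with $ne<p-1$, for semistable varieties of every dimension.

\subsection{Main results}\label{sec:MR}
Let $\pi$ be a uniformizer of $k$ and let $d=\dim(X)\ge 1$. A {\sl semistable model} of
$X$ is a projective $\sO_k$-scheme $\sX$ with a divisor $\sD$ such that
$X=\sX_k\setminus\sD_k$, and such that $(\sX,\sD)$ is, \'etale locally, \'etale over
\begin{equation}\label{eqn:chart}
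 \left(\Spec \sO_k[t_0,\ldots,t_d]/(t_0\cdots t_r-\pi^a),\ \{t_{r+1}\cdots t_{r'}=0\}\right)
\end{equation}
for some $a\ge1$ and $0\le r\le r'\le d$. This notion is stable under finite extensions
of $k$. We say that the model has good reduction if $\sX$ is smooth over $\sO_k$.

Let $\pi_1^\tm(X)$ be the fundamental group which classifies covers tamely ramified along
$\sD_k$. It is all of $\pi_1(X)$ if $\Char(k)=0$. Let $W\subset\pi_1^\tm(X)$ be the closed
normal subgroup generated by the wild inertia groups at the generic points of the special
fiber $\sX_s$. It maps onto the wild inertia subgroup $P_k$ of the absolute Galois group
$G_k$. We let
\[
 W_0=\Ker(W\to P_k), \qquad \pi_1^{\log}(\sX)=\pi_1^\tm(X)/W .
\]
The second group is the Kummer \'etale fundamental group of $\sX$
(cf. \cite[Thm.~7.6]{Illusie}).

A {\sl local system} on $X$ will mean a continuous representation
$\rho\colon\pi_1^\tm(X)\to GL_n(\Lambda)$. Here $\Lambda$ is either $\ov{\Q}_\ell$ with
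$\ell\ne p$, or a discrete algebraically closed field of characteristic different from
$p$. We call $\rho$ {\sl log tame} if it is trivial on $W$. Our main result is the
following.

\begin{thm}\label{thm:Main-1}
Let $k$ be a $p$-adic field of absolute ramification index $e$ and assume that $X$ has a
semistable model. Let $\rho$ be a local system of rank $n$ on $X$ with $ne<p-1$. Then
the following hold.
\begin{enumerate}
\item $\rho$ is trivial on $W_0$. That is, it factors through
$\pi_1^{\log}(\sX)\times_{G_k/P_k}G_k$.
\item There is a decomposition
\[
 \rho\cong\bigoplus_i \Ind_{X_{k_i}}^{X}(\psi_i\otimes\rho_i),
\]
where $k_i/k$ is a finite tamely ramified extension, $\psi_i$ is a character of
$G_{k_i}$, and $\rho_i$ is a log tame local system on $X_{k_i}$.
\item If $\rho$ is geometrically irreducible, then it is the twist of a log tame local
system by a character of $G_k$.
\end{enumerate}
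\end{thm}

The theorem fails for $ne=p-1$, even for geometrically irreducible $\rho$
(cf. \S~\ref{sec:Ex}). Its first consequence concerns the Galois representations
$\rho_x$ at the closed points of $X$. These points may be arbitrarily ramified over $k$.

\begin{cor}\label{cor:Main-2}
Under the assumptions of Theorem~\ref{thm:Main-1}, there is a representation $\sigma$ of
$P_k$ such that $\rho_x|_{P_{k(x)}}\cong\sigma|_{P_{k(x)}}$ for every closed point
$x\in X$. In particular, if $\rho_x$ is tamely ramified for one $x\in X(k)$, then it is
tamely ramified for every closed point $x$.
\end{cor}

For curves and large $p$, no assumption on the reduction is needed. We let
$C(g,b)=b!\,|GL_{2g}(\Z/3)|$.

\begin{cor}\label{cor:Main-3}
Let $X$ be any smooth geometrically connected hyperbolic curve of genus $g$ with $b$
geometric punctures over a $p$-adic field $k$, and assume that $p>C(g,b)ne+1$. Then every
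local system of rank $n$ on $X$ becomes log tame on the stable marked model after a finite
extension of $k$.
\end{cor}

For a curve over a number field $F$, the primes at which a local system of rank $n$ is
geometrically wild are therefore bounded in terms of $g$, $b$, $n$ and $[F:\Q]$ alone
(apart from the prime $\ell$ attached to the coefficients).

\vskip .2cm

Let $Z$ be an irreducible component of the geometric special fiber. Let $Z^\circ\subset Z$
be the open set of points which are smooth on that fiber and do not lie on $\sD$.
Theorem~\ref{thm:Main-1} implies that $\rho$ specializes to a local system $\rho_Z$ of the
same rank on $Z^\circ$ (cf. \S~\ref{sec:Fin}). The next result extends the finiteness
theorem of Grothendieck and Yoshida to our range of ranks. In rank one, the characters
$\rho_Z$ account for the finite part of that theorem, and the ways of gluing them account
for $\widehat{\Z}^r$.

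\begin{thm}\label{thm:Main-4}
Let $k$, $X$ and $n$ be as in Theorem~\ref{thm:Main-1}. As $\rho$ runs through all
$\ov{\Q}_\ell$-local systems of rank $n$ on $X$, the semisimplifications of the $\rho_Z$
lie in finitely many isomorphism classes.
\end{thm}

In the case of good reduction, we get a complete classification. Let $\ff$ be the residue
field of $k$ and let $X_s=\sX_s\setminus\sD_s$. We let $L_n(X)$ be the set of
geometrically irreducible $\ov{\Q}_\ell$-local systems of rank $n$ on $X$, up to
isomorphism and twisting by characters of $G_k$. We define $L_n(X_s)$ in the same way,
using tame lisse sheaves on $X_s$ and characters of $G_\ff$.

\begin{thm}\label{thm:Main-5}
Let $k$, $X$ and $n$ be as in Theorem~\ref{thm:Main-1}, and assume that the model has good
reduction.
\begin{enumerate}
\item The specialization map induces a bijection $L_n(X_s)\xrightarrow{\cong}L_n(X)$.
\item $L_n(X)$ is finite and its cardinality does not depend on $\ell\neq p$.
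\item If $X$ is a curve, then $L_n(X)$ is in bijection with the cuspidal automorphic
representations of $GL_n$ over $\ff(X_s)$ which are unramified on $X_s$, have depth zero
along $\sD_s$, and are fixed by no non-trivial twist by a character of the degree, taken
up to such twists.
\end{enumerate}
\end{thm}

In positive characteristic, a bound on the slopes takes the place of the bound on $e$.
For a generic point $\eta$ of $\sX_s$, let $K_\eta^\tm$ be the maximal tame extension of
the completion of $k(X)$ at $\eta$, with valuation $v$ normalized by $v(\pi)=1$.

\begin{thm}\label{thm:Main-6}
Let $k$ be a local field of characteristic $p$, let $X$ have a semistable model, and let
$\rho$ be a local system of rank $n<p$ on $X$. Assume for every $\eta$ that each character
of the wild inertia group which occurs in $\rho$ is given by an equation $z^p-z=f$ with
$f\in K^\tm_\eta$ and $v(f)>-p/n$. Then the conclusions of Theorem~\ref{thm:Main-1} and
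Corollary~\ref{cor:Main-2} hold for $\rho$.
\end{thm}

We do not obtain a theory in all ranks. Also, when $\sX$ is not smooth, we give no
automorphic description of the ways in which the $\rho_Z$ are glued.

\subsection{An application to Galois covers}
Let $G$ be a finite group with an abelian Sylow $p$-subgroup $S$. Let $m(G)$ be the
largest order of an element of $N_G(S)/C_G(S)$. The proof of Theorem~\ref{thm:Main-1}
also yields the following.

\begin{thm}\label{thm:Main-7}
Let $k$ be a $p$-adic field with $m(G)e<p-1$ and let $X$ have a semistable model. Then
every $G$-torsor over $X$ extends to a Kummer \'etale torsor over the model after a finite
extension of $k$.
\end{thm}

If $S$ is cyclic and $X=\mathbb{P}^1\setminus\{0,1,\infty\}$, this is the criterion for
potentially good reduction of \cite[Thm.~5.2]{Obus}. Theorem~\ref{thm:Main-7} allows the
base to degenerate. For instance, it says that a $G$-cover of $\mathbb{P}^1_k$ with any
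configuration of at least three rational branch points reduces to an admissible cover.

\subsection{Outline of proofs}
Unlike \cite{Raynaud-99} and \cite{Obus}, we never take the stable reduction of a cover.
We stay over $k$ and study the local field $K$ at a generic point $\eta$ of the special
fiber. Since $n<p$, the wild inertia group of $K$ acts through a finite group $\sA_\eta$
of characters.

The first step is to attach a leading term $c(\chi)$ to each non-zero $\chi\in\sA_\eta$.
We embed $K$ in a field with algebraically closed residue field and use Serre's local
class field theory. The idea of measuring ramification through such embeddings is that of
Borger \cite{Borger}, and $c(\chi)$ is a form of Kato's refined Swan conductor
\cite{Kato-87}, \cite{Kato-89}. In general it depends on the embedding. The inequality
$ne<p-1$ is used to show that it does not (cf. Proposition~\ref{prop:rigid}). The product
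of the leading terms then defines a function $a_\eta$ on the component through $\eta$.

The second step is a positivity statement (cf. Proposition~\ref{prop:positive}). The
function $a_\eta$ has no pole on the smooth locus of the special fiber, and along the
double locus a pole on one branch is paid for by a zero on the other. We prove this by
comparing $a_\eta$ with the discriminant of a finite algebra over a two-dimensional
regular local ring. To treat both branches of a node at once, we view a small annulus as a
double cover of a disc. Discriminants have been used to study the variation of conductors
by Deligne-Laumon \cite{Laumon}, L\"utkebohmert \cite{Lut} and Bah \cite{Bah}. The last
two work over $\ov{k}$. For us it is essential to allow only tame extensions of $k$ at this
step.

The third step is global. Since the special fiber is projective, positivity forces
$a_\eta$ to be a unit on the smooth locus. If some $\chi$ did not come from $k$, we could
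cancel its leading term at one point by adding a character of $k$. This would create a
zero (cf. Theorem~\ref{thm:constant}). Finally, logarithmic purity and the connectedness
of the special fiber pass from the generic points to the whole group $W$.

\subsection{Notations}
For a field $M$, we let $\ov{M}$ be a separable closure and $G_M=\Gal(\ov M/M)$. We write
$H^1(M)=\Hom_{\rm cont}(G_M,\Q_p/\Z_p)$. If $M$ is henselian and discretely valued, we let
$v_M$, $\sO_M$ and $\fm_M$ be its normalized valuation, its valuation ring and the maximal
ideal. We let $M^\nr\subset M^\tm$ be its maximal unramified and tame extensions, and
$P_M=\Gal(\ov M/M^\tm)$. A finite extension is totally ramified if its ramification index
equals its degree.

For a valued field $M$, we let $\gr M=\bigoplus_t\{v\ge t\}/\{v>t\}$ and let $\ini(z)$ be
the class of $z\in M^\times$ in degree $v(z)$. An extension of valued fields induces an
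inclusion of graded rings. We shall often write $\pi$ for $\ini(\pi)$.

\section{Leading terms of conductors and differents}\label{sec:Local}
This section is about classical local fields. Its goal is the conductor-discriminant
formula for leading terms, Proposition~\ref{prop:product}. This is a variant of a formula
of Kato \cite{Kato-87}. We include a proof in the normalization that we need. All residue
fields have characteristic $p$.

\subsection{The leading term of the different}
Let $L/M$ be a separable totally ramified extension of degree $N$ of henselian discrete
valuation fields. Let $\varpi$ be a uniformizer of $L$ with minimal polynomial $f$. We set
\[
 \fd_{L/M}=\ini(\varpi^{1-N}f'(\varpi))\in\gr L .
\]

\begin{lem}\label{lem:different}
We have the following.
\begin{enumerate}
\item $\fd_{L/M}$ does not depend on $\varpi$ and is multiplicative in towers. It equals
$N$ if $p\nmid N$.
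\item If $M'/M$ has ramification index one, then $L'=L\otimes_MM'$ is a totally ramified
extension of $M'$ and $\fd_{L'/M'}=\fd_{L/M}$.
\item $\ini(\disc(1,\varpi,\ldots,\varpi^{N-1}))=\pm\,\fd_{L/M}^N\ini(\varpi)^{N(N-1)}$.
\end{enumerate}
\end{lem}
\begin{proof}
We write $z\in L^\times$ as $\sum_{i=0}^{N-1}z_i\varpi^i/f'(\varpi)$ with $z_i\in M$.
Euler's formula gives $\Tr(z)=z_{N-1}$. On the other hand,
$\varpi^{1-N}f'(\varpi)z=\sum z_i\varpi^{i+1-N}$, and the valuations of these terms are
distinct modulo $v(M^\times)$. Hence $v(\Tr(z))\ge v(\fd_{L/M})+v(z)$, and
\[
 \ini(\Tr(z))=\fd_{L/M}\ini(z)\quad\text{whenever}\quad v(\fd_{L/M})+v(z)\in v(M^\times).
\]
These two properties characterize $\fd_{L/M}$. This proves the independence, and the
multiplicativity follows from the transitivity of the trace. The last claim of (1) and
claim (2) hold because $f$ is an Eisenstein polynomial, over $M$ and over $M'$. For (3),
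the discriminant is $\pm\Nm(f'(\varpi))$, and $\ini(\Nm(z))=\pm\ini(z)^N$ for all $z$, as
one checks on units and on $\varpi$.
\end{proof}

\subsection{Recollection of Serre's local class field theory}\label{sec:Serre}
For the rest of this section, $M$ is a complete discrete valuation field with
algebraically closed residue field $\kappa$. The groups $U^j_M=1+\fm_M^j$, for $j\ge1$, are
connected pro-algebraic groups over $\kappa$. We shall use the following results of
\cite[\S\S~2--4]{Serre-61}.
\begin{enumerate}
\item[(a)] There is a canonical isomorphism $H^1(M)\cong\Ext(U^1_M,\Q_p/\Z_p)$. Restriction
to a finite separable extension corresponds to pull-back by the norm.
\item[(b)] The Swan conductor $\sw(\chi)$ is at most $j$ if and only if $\chi$ restricts to
zero on $U^{j+1}_M$. We let $\Fil_jH^1(M)$ be the group of such $\chi$.
\item[(c)] The functor $\Ext(-,\Q_p/\Z_p)$ is exact on connected pro-algebraic groups. One
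has $\Ext(\G_a,\Q_p/\Z_p)=\kappa$, where $c$ corresponds to the cover $y^p-y=cz$.
\end{enumerate}
We thus have isomorphisms
\begin{equation}\label{eqn:graded}
 \Fil_jH^1(M)/\Fil_{j-1}H^1(M)\xrightarrow{\cong}\fm_M^{-j}/\fm_M^{1-j}\qquad(j\ge1).
\end{equation}
For $\chi\neq0$, we let $c_M(\chi)\in\gr M$ be its image for $j=\sw(\chi)$.

\begin{lem}\label{lem:c}
Let $\chi\in H^1(M)$ be non-zero.
\begin{enumerate}
\item If $M'/M$ has degree $m$ prime to $p$, then $c_{M'}(\chi)=m\,c_M(\chi)$.
\item If $\Char(M)=0$ and $\sw(p\chi)>v_M(p)/(p-1)$, then
$c_M(p\chi)=\ini(p)\,c_M(\chi)$.
\end{enumerate}
\end{lem}
\begin{proof}
In (1), the norm maps $U^{mj}_{M'}$ to $U^j_M$ and $U^{mj+1}_{M'}$ to $U^{j+1}_M$, and it
is multiplication by $m$ on the quotients. In (2), $p\chi$ is the pull-back of $\chi$ by
the $p$-th power map. For $j>v_M(p)/(p-1)$, this map is an isomorphism
$U^j_M\to U_M^{j+v_M(p)}$ and is multiplication by $p$ on the graded pieces.
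\end{proof}

\subsection{The product formula}

\begin{prop}\label{prop:product}
Let $\sA\subset H^1(M)$ be a finite subgroup and let $L/M$ be the abelian extension which
it cuts out. Then
\[
 \fd_{L/M}^{|\sA|}\prod_{\chi\in\sA\setminus\{0\}}c_M(\chi)=1 .
\]
\end{prop}
\begin{proof}
We use induction on $|\sA|$ and assume $\sA\ne0$. Let $i$ be the smallest Swan conductor
of a non-zero element of $\sA$. It is attained by some $\psi$ of order $p$. Let $M'/M$ be
the extension cut out by $\psi$ and let $\fd=\fd_{M'/M}$. One has $v_{M'}(\fd)=(p-1)i$.

For $z\in\fm_{M'}$, we have $\Nm(1+z)=1+\Tr(z)+\Nm(z)+\Tr(z')$ with $v(z')\ge2v(z)$
(cf. \cite[Chap.~V, \S~3]{Serre-LF}). Let $j\ge i$ and $j'=i+p(j-i)$. By the proof of
Lemma~\ref{lem:different}, the norm induces a map
$U^{j'}_{M'}/U^{j'+1}_{M'}\to U^j_M/U^{j+1}_M$. It is $z\mapsto\fd z$ if $j>i$, and
$z\mapsto z^p+\fd z$ if $j=i$. Suppose that $\sw(\chi)=j$ and let $c=c_M(\chi)$. It follows
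that $\chi|_{M'}$ lies in $\Fil_{j'}H^1(M')$ and that its image under \eqref{eqn:graded} is
\[
 c'=\fd c\ \text{ if }j>i,\qquad c'=c^{1/p}+\fd c\ \text{ if }j=i .
\]
Since $\psi|_{M'}=0$, we get $c_M(\psi)^{p-1}=-\fd^{-p}$. Hence
\begin{equation}\label{eqn:product-0}
 \prod_{t\in\F_p^\times}c_M(t\psi)=\fd^{-p}.
\end{equation}

We now let $\chi\in\sA\setminus\F_p\psi$. By the minimality of $i$, all the characters
$\chi+t\psi$ have the same Swan conductor $j\ge i$. The product
$\prod_{t\in\F_p}c_M(\chi+t\psi)$ is therefore $c^p$ if $j>i$, and
$c^p-c_M(\psi)^{p-1}c=c^p+\fd^{-p}c$ if $j=i$. In both cases it equals $(c'/\fd)^p$. In
particular, $c'\neq0$, so that $c'=c_{M'}(\chi)$. Taking the product over the non-zero
elements of $\sA'=\sA/\F_p\psi\subset H^1(M')$, and using \eqref{eqn:product-0} and
induction, we find
\[
 \prod_{\chi\in\sA\setminus\{0\}}c_M(\chi)
 =\fd^{-|\sA|}\prod_{\chi'\in\sA'\setminus\{0\}}c_{M'}(\chi')^p
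 =(\fd\,\fd_{L/M'})^{-|\sA|}.
\]
We conclude by Lemma~\ref{lem:different}(1).
\end{proof}

\section{Rigid characters of wild inertia}\label{sec:Rigid}
We now pass to imperfect residue fields. From here until the end of
\S~\ref{sec:Generic}, $k$ denotes a complete discrete valuation field with uniformizer
$\pi$ and {\sl algebraically closed} residue field $\F$ of characteristic $p$. We let
$e=v_k(p)$ if $\Char(k)=0$. We normalize all valuations by $v(\pi)=1$, and fix a
multiplicative system of elements $\pi^t\in\gr\ov k$ for $t\in\Q$.

In this section, $K\supset k$ is a complete discrete valuation field with uniformizer
$\pi$ and arbitrary residue field $\kappa$. Each homogeneous element of $\gr\ov K$ is of
the form $b\pi^t$ with $b$ algebraic over $\kappa$. We call $b$ its {\sl coefficient}.

\subsection{Test fields}
We let $\sW(K)=\Hom_{\rm cont}(P_K,\Q_p/\Z_p)$. It is a module over $G_K/P_K$. We fix a
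topological generator $\tau$ of $\Gal(K^\tm/K^\nr)=\Gal(k^\tm/k)$. For $m$ prime to $p$,
we let $K_m=K^\nr(\pi^{1/m})$ and let $\sW_m(K)\subset\sW(K)$ be the kernel of the
cyclotomic polynomial $\Phi_m(\tau)$. Since tame inertia has order prime to $p$, we have
\begin{equation}\label{eqn:decomp}
 \sW(K)=\bigoplus_{p\nmid m}\sW_m(K),\qquad
 H^1(K_m)=\sW(K)^{\tau^m}=\bigoplus_{m'\mid m}\sW_{m'}(K).
\end{equation}
An Eisenstein polynomial over $k_m$ remains Eisenstein over $K_m$. Hence
$\sW(k)\subset\sW(K)$. We call the elements of this subgroup {\sl constant}.

A {\sl test field} is a complete discrete valuation field $M\supset K$ with algebraically
closed residue field and with $v_M(\pi)$ prime to $p$, together with a $K$-embedding
$\ov K\subset\ov M$. It defines a map $\sW(K)\to\sW(M)$, $\chi\mapsto\chi_M$. If
$\chi_M\ne0$, we choose a finite tame extension $M'/M$ with $\chi_M\in H^1(M')$ and let
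\[
 c(\chi_M)=v_{M'}(\pi)^{-1}c_{M'}(\chi_M)\in\gr\ov M,\qquad \slp(\chi_M)=-v(c(\chi_M)).
\]
These do not depend on $M'$ by Lemma~\ref{lem:c}(1). We call $\slp(\chi_M)$ the slope, and
give the zero character the slope zero.

We fix one test field $M_0$ which has uniformizer $\pi$ and whose residue field is an
algebraic closure of $\kappa$. Then $\gr\ov M_0=\gr\ov K$. We write $c(\chi)$ and
$\slp(\chi)$ for the invariants of $\chi_{M_0}$.

\begin{defn}
A character $\chi\in\sW(K)$ is {\sl rigid} if, for every test field $M$, one has
$\chi_M\neq0$ and $c(\chi_M)\in\F_p^\times\cdot c(\chi)$.
\end{defn}

By \eqref{eqn:graded}, a sum of characters with distinct slopes has the leading term of
the summand of largest slope. Thus a sum of rigid characters with distinct slopes is rigid.

\begin{lem}\label{lem:tot-ram}
We have the following.
\begin{enumerate}
\item A non-zero $\chi\in H^1(K_m)$ which cuts out a totally ramified extension of $K_m$ is
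rigid.
\item Every non-zero constant character $\psi$ is rigid, and the coefficient of $c(\psi)$
lies in $\F^\times$. For every $b\in\F^\times$ and every positive $t\in\frac1m\Z$, there
is $\psi\in H^1(k_m)$ with $c(\psi)=b\pi^{-t}$.
\item If $\chi\in\sW_m(K)$ is rigid, then the denominator of $\slp(\chi)$ is exactly $m$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\chi$ be as in (1), of order $p^r$, and let $M$ be a test field. The hypothesis
persists if we enlarge $m$, so we can assume that $v_M(\pi)$ divides $m$. Then
$M'=M(\pi^{1/m})$ has ramification index one over $K_m$. Let $L$ and $L'$ be the
extensions of $K_m$ cut out by $\chi$ and $p\chi$. By Lemma~\ref{lem:different}(2),
$\chi_M$ has order $p^r$. We apply Proposition~\ref{prop:product} over $M'$ to the groups
generated by $\chi_M$ and by $p\chi_M$, and divide. This gives
\[
 -c(\chi_M)^{p^{r-1}(p-1)}=\fd_{L'/K_m}^{p^{r-1}}\,\fd_{L/K_m}^{-p^r}.
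\]
The same formula holds for $M_0$, and (1) follows. If $\chi$ is constant, it also holds
for the leading term computed over $k$ itself. Hence (2) follows from the surjectivity of
\eqref{eqn:graded} for $k_m$, after multiplying $\psi$ by an integer prime to $p$ if
necessary.

For (3), we note that \eqref{eqn:graded} for $M_0(\pi^{1/m})$ is $\tau$-equivariant. On the
graded piece of degree $-\slp(\chi)$, the element $\tau$ acts by a root of unity $\zeta$
whose order is the denominator of $\slp(\chi)$. Since $\Phi_m(\tau)\chi=0$, we get
$\Phi_m(\zeta)=0$. As $p\nmid m$, this says that $\zeta$ has order $m$.
\end{proof}

\subsection{Small characters}
We define a subgroup $\sS(K)=\bigoplus_m\sS_m$ of $\sW(K)$ as follows. If $\Char(k)=0$, we
let $\sS_m=\sW_m(K)$ when $me<p-1$, and $\sS_m=0$ otherwise. If $\Char(k)=p$, we let
$\sS_m$ consist of the elements of $\sW_m(K)$ which are Artin-Schreier classes of some
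$f\in K_m$ with $v(f)>-p/m$.

\begin{prop}\label{prop:rigid}
Every non-zero element of $\sS(K)+\sW(k)$ is rigid.
\end{prop}
\begin{proof}
By \eqref{eqn:decomp} and Lemma~\ref{lem:tot-ram}(3), it is enough to treat a non-zero
$\chi\in\sS_m+\sW_m(k)$.

We first assume that $\Char(k)=0$. If $me\ge p-1$, then $\chi$ is constant and we are done.
We therefore assume $me<p-1$, and show by induction on the order that every non-zero
$\chi\in H^1(K_m)$ is rigid. Suppose that $\chi$ has order $p$ and that the extension
$L/K_m$ which it cuts out is not totally ramified. The residue field of $K_m$ is separably
closed. Hence $L$ has uniformizer $\pi^{1/m}$ and $\sO_L=\sO_{K_m}[z]$, where the residue
class of $z$ is purely inseparable over the residue field of $K_m$. The different is
generated by $\prod_{g\ne1}(z-gz)$, so it is $(\pi^{\delta/m})$ with $\delta\ge p-1$. But
$p\pi^{-\delta/m}=\Tr(\pi^{-\delta/m})$ is integral, so that $me\ge p-1$. This is a
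contradiction. Thus $\chi$ is rigid by Lemma~\ref{lem:tot-ram}(1).

If $p\chi\neq0$, then $p\chi$ is rigid by induction and its slope is at least
$1/m>e/(p-1)$. Lemma~\ref{lem:c}(2) gives $c(\chi_M)=\ini(p)^{-1}c(p\chi_M)$ for every test
field $M$. Hence $\chi$ is rigid.

We now assume that $\Char(k)=p$. A non-zero element of $\sS_m$ is the class of some $f$
with $-p<v_{K_m}(f)<0$. It cuts out a totally ramified extension, so it is rigid, and its
slope is less than $p/m$. We write $\chi=\chi'+\psi$ with $\chi'\in\sS_m$ and
$\psi\in\sW_m(k)$. If $\slp(\psi)\ge p/m$, then the two slopes differ and $\chi$ is rigid.
Otherwise $\psi$ has Swan conductor less than $p$ over $k_m$. It is then killed by $p$ and
lies in $\sS_m$, so that $\chi\in\sS_m$.
\end{proof}

\begin{defn}\label{defn:small}
A continuous homomorphism $\rho$ from $G_K$ to a finite group is {\sl small} if
$\rho(P_K)$ is abelian and its character group $\sA\subset\sW(K)$ lies in
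$\sS(K)+\sW(k)$. In this case, we let $a(\rho)$ be the coefficient of
$\prod_{\chi\in\sA\setminus\{0\}}c(\chi)$.
\end{defn}

\begin{prop}\label{prop:a}
Let $\rho$ be small. Then $a(\rho)$ lies in the perfect closure of $\kappa$.

Let $\sK\supset K$ be a complete discrete valuation field which has a root $\pi^{1/m}$ as
a uniformizer, with $p\nmid m$. Assume that the extension $L/\sK$ cut out by $\rho$ is
totally ramified of degree $N$, and has a uniformizer $\varpi$ with
$\ini(\varpi)^N=\ini(\pi^{1/m})$. Write $\fd_{L/\sK}=\delta\ini(\varpi)^j$ with $\delta$ in
the residue field of $\sK$. Then
\[
 \delta^{|\sA|}\,a(\rho)\in\F_p^\times .
\]
\end{prop}
\begin{proof}
Let $A=\prod_{\chi\ne0}c(\chi)$. The group $\mu_{p-1}\subset\Z_p^\times$ acts freely on
$\sA\setminus\{0\}$, and the product of the leading terms over the orbit of $\chi$ is
$-c(\chi)^{p-1}$. It follows from Proposition~\ref{prop:rigid} that, for every test field
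$M$, the map $\sA\to\sW(M)$ is injective and
\begin{equation}\label{eqn:a-0}
 A=\prod_{\chi\in\sA\setminus\{0\}}c(\chi_M)\quad\text{in }\gr\ov M .
\end{equation}
If we compose the embedding $\ov K\subset\ov M$ with an element of $G_K$, the right side
does not change, because $\sA$ is $G_K$-stable. Hence $A$ is $G_K$-invariant and lies in
the perfection of $\gr K$. The denominator of its degree is prime to $p$, so the degree is
an integer. This proves the first claim.

We next embed $\sK$ in a test field $M$ with the same uniformizer. Let $M'$ be the maximal
tame subextension of $LM/M$. Then $LM/M'$ is abelian with character group $\sA$. By
Lemma~\ref{lem:different}, we have $\fd_{L/\sK}=[M':M]\,\fd_{LM/M'}$. Now
Proposition~\ref{prop:product} and \eqref{eqn:a-0} give
$\fd_{L/\sK}^{|\sA|}A\in\F_p^\times$. Since $\pi=\ini(\varpi)^{mN}$, this is the second
claim.
\end{proof}

\section{Positivity along the special fiber}\label{sec:Pos}
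In this section, we shall bound the poles of the functions $a(\rho)$ when $\rho$ comes
from an \'etale cover of the whole generic fiber.

\subsection{An inequality for discriminants}
Let $\sO$ be a complete discrete valuation ring with uniformizer $\pi_1$ and algebraically
closed residue field $F$ of characteristic $p$. Let $R=\sO[[s]]$ and let $\sK$ be the
completion of its fraction field at the prime $(\pi_1)$. The residue field of $\sK$ is
$F((s))$. For $0\neq f\in R$, we let $w(f)$ be the order in $s$ of the reduction of
$\pi_1^{-v_\sK(f)}f$. This is a non-negative additive function of $f$.

We call a finite \'etale $\sK$-algebra {\sl prepared} if it is a product of totally
ramified extensions $L_i/\sK$, each having a uniformizer $\varpi_i$ with
$\ini(\varpi_i)^{N_i}=\ini(\pi_1)$, where $N_i=[L_i:\sK]$. We then write
$\fd_{L_i/\sK}=\delta_i\ini(\varpi_i)^{j_i}$ with $\delta_i\in F((s))^\times$.

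\begin{lem}\label{lem:disc}
Let $B$ be the normalization of $R$ in a finite \'etale algebra over its fraction field.
If $B\otimes_R\sK=\prod_iL_i$ is prepared, then
\[
 \sum_iN_i\ord_s(\delta_i)\le w(\disc(B/R)).
\]
\end{lem}
\begin{proof}
The ring $B$ is finite over $R$ and normal of dimension two, so it is Cohen-Macaulay.
Hence it is a free $R$-module. Moreover, $B\otimes_R\sO_\sK=\prod_i\sO_{L_i}$. Let $v_i$ be
the valuation of $L_i$ with $v_i(\pi_1)=1$.

The $F((s))$-vector space $V=\prod_i\sO_{L_i}/\pi_1$ has the basis $\varpi_i^j$ with
$0\le j<N_i$. We give $\varpi_i^j$ the weight $j/N_i$, and let $V^t$ be the span of the
basis vectors of weight at least $t$. The submodule $\ov B=B/\pi_1B$ is an
$F[[s]]$-lattice in $V$.

Let $t<1$ be a weight. We claim that the coordinates $\beta_i$ of weight $t$ of any element
of $\ov B\cap V^t$ lie in $F[[s]]$. Indeed, a lift $b\in B$ of this element has
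$v_i(b)\ge t$ for all $i$. Let $N$ be a common multiple of the $N_i$. Then
$b^N\pi_1^{-Nt}$ is integral at every height one prime of $B$, and hence lies in $B$. Its
residue class at the $i$-th prime above $\pi_1$ is $\beta_i^N$. Thus $\beta_i$ is integral
over $F[[s]]$, which proves the claim.

We choose a basis of $\ov B$ adapted to the filtration by the saturated submodules
$\ov B\cap V^t$. Its matrix with respect to the $\varpi_i^j$ is block triangular. By the
claim, the diagonal blocks have entries in $F[[s]]$. Hence its determinant $\Delta$ is a
non-zero element of $F[[s]]$. We lift this basis to an $R$-basis of $B$ and compute its
discriminant with Lemma~\ref{lem:different}(3). We get
\[
 w(\disc(B/R))=2\ord_s(\Delta)+\sum_iN_i\ord_s(\delta_i),
\]
and the lemma follows.
\end{proof}

\begin{lem}\label{lem:prepare}
Let $\sK_0$ be the completion at $(\pi_1)$ of the fraction field of $\sO[[\lambda]]$, and
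let $E$ be a finite \'etale $\sK_0$-algebra. There is $\phi\in s\sO[[s]]$ with non-zero
reduction such that $E$ becomes prepared after the base change $\sK_0\to\sK$,
$\lambda\mapsto\phi(s)$.
\end{lem}
\begin{proof}
We first consider the substitutions $\lambda=s^{p^r}$. The union over $r$ of the resulting
fields is a henselian discrete valuation field with perfect residue field. Over this
union, each factor of $E$ is given by an Eisenstein polynomial over an unramified
extension. Hence the same is true for some finite $r$.

Any finite extension of $F((s))$ is of the form $F((s'))$, and we can lift its inclusion to
a substitution $s=\phi_1(s')$ over $\sO$. Such a base change preserves Eisenstein
polynomials. We use one of them to split the unramified extensions. We use another to
adjoin $N_i$-th roots of the residue classes of $\varpi_i^{N_i}/\pi_1$, and then rescale
the $\varpi_i$.
\end{proof}

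\subsection{The cycle of a small cover}
Let $X$ be a variety over $k$ with a semistable model $(\sX,\sD)$, defined as in
\S~\ref{sec:MR}. For a generic point $\eta$ of $\sX_s$, let $K_\eta$ be the completion of
$k(X)$ at $\eta$. It has uniformizer $\pi$.

Let $\rho\colon\pi_1^\tm(X)\to G$ be a continuous homomorphism to a finite group and let
$Y\to X$ be the associated $G$-torsor. We say that $\rho$ is {\sl small} if its restriction
to each $G_{K_\eta}$ is small. We then let $\sA_\eta$ and $a_\eta$ be the group and the
function given by Definition~\ref{defn:small}. By Proposition~\ref{prop:a}, some $p$-power
of $a_\eta$ is a rational function on $\ov{\{\eta\}}$. We can therefore form the cycle with
rational coefficients
\begin{equation}\label{eqn:cycle}
 \sum_\eta\frac{1}{|\sA_\eta|}\,{\rm div}(a_\eta)=\sum_z\nu(z)[z],
\end{equation}
where $z$ runs through the points of codimension one of $\sX_s$.

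\begin{prop}\label{prop:positive}
If $\rho$ is small, then $\nu(z)\ge0$ for every $z$.
\end{prop}
\begin{proof}
We first describe $\sX$ near $z$. Let $\sO$ be a complete discrete valuation ring
dominating $\sO_k[T_1,\ldots,T_{d-1}]_{(\pi)}$, with uniformizer $\pi$ and with residue
field $F$ an algebraic closure of $\F(T_1,\ldots,T_{d-1})$.

If $z$ is a smooth point of $\sX_s$, we choose \'etale coordinates $x,T_1,\ldots,T_{d-1}$
at $z$ in which $z$ is cut out by $\pi$ and $x$. This is possible because $\F$ is perfect.
If $z\in\sD$, we take $x$ to be an equation of $\sD$. We obtain a morphism
$\Spec\sO[[x]]\to\sX$ which sends the closed point to $z$, and
\[
 \nu(z)=\ord_x(a_\eta)/|\sA_\eta| .
\]
Otherwise, exactly two of the coordinates $t_0,\ldots,t_r$ in \eqref{eqn:chart} vanish at
$z$, and $z\notin\sD$. We obtain in the same way a morphism
$\Spec\sO[[x,y]]/(xy-\pi^a)\to\sX$. The two branches $\Spec F[[x]]$ and $\Spec F[[y]]$
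dominate components with generic points $\eta$ and $\eta'$, which may coincide, and
\[
 \nu(z)=\ord_x(a_\eta)/|\sA_\eta|+\ord_y(a_{\eta'})/|\sA_{\eta'}| .
\]

{\sl The smooth case.} We put $x=\lambda^q$, where $q$ is the ramification index of $Y$
along $\{x=0\}$. Since this ramification is tame, Abhyankar's lemma shows that the
pull-back of $Y$ extends to a finite \'etale $\sO[[\lambda]][1/\pi]$-algebra. We apply
Lemma~\ref{lem:prepare} to it with $\pi_1=\pi$, and let $B$ be the normalization of
$R=\sO[[s]]$ in its pull-back. Then $B[1/\pi]$ is \'etale over $R[1/\pi]$, so that
$w(\disc(B/R))=0$. Each factor $L_i$ of $B\otimes_R\sK$ is the extension of
$\sK\supset K_\eta$ cut out by $\rho$. Proposition~\ref{prop:a} gives
$\ord_s(\delta_i)=-\nu(z)\ord_s(\ov x)$, where $\ov x$ is the reduction of $x$. Hence
$\nu(z)\ge0$ by Lemma~\ref{lem:disc}.

{\sl The case of a double point.} Let $m$ be prime to $p$. We let $\pi_1=\pi^{1/m}$,
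$\sO_1=\sO[\pi_1]$ and
\[
 R_1=\sO_1[[x_1,y_1]]/(x_1y_1-\pi_1^a),\qquad x=x_1^m,\quad y=y_1^m .
\]
The pull-back of $Y$ is a finite \'etale $R_1[1/\pi]$-algebra $C$ of rank $|G|$. With
$\lambda=x_1+y_1$, we have
\[
 R_1=\sO_1[[\lambda]][x_1]/(x_1^2-\lambda x_1+\pi_1^a).
\]
Hence $C$ is free over the principal ideal domain $\sO_1[[\lambda]][1/\pi]$, with
discriminant $(\lambda^2-4\pi_1^a)^{|G|}$ up to a unit. We choose $\lambda=\phi(s)$ by
applying Lemma~\ref{lem:prepare} to $C\otimes\sK_0$, and let $h=w(\phi)>0$. Let $B$ be the
normalization of $R=\sO_1[[s]]$ in the generic fiber of the pull-back of $C$. The ring
$B[1/\pi]$ contains this pull-back. Thus $\disc(B/R)$ divides
$(\phi^2-4\pi_1^a)^{|G|}$ in $R[1/\pi]$, and
\begin{equation}\label{eqn:positive-0}
 w(\disc(B/R))\le2h|G| .
\end{equation}

By Hensel's lemma, $R_1\otimes_{\sO_1[[\lambda]]}\sK=\sK\times\sK$. The first factor is an
extension of $K_\eta$ in which $x$ reduces to $\ov\phi^{\,m}$. The second is an extension
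of $K_{\eta'}$ in which $y$ reduces to $\ov\phi^{\,m}$. The fields $L_i$ above either
factor have total degree $|G|$. By Proposition~\ref{prop:a}, $\ord_s(\delta_i)$ equals
$-mh\ord_x(a_\eta)/|\sA_\eta|$ above the first factor, and
$-mh\ord_y(a_{\eta'})/|\sA_{\eta'}|$ above the second. Lemma~\ref{lem:disc} and
\eqref{eqn:positive-0} now give
\[
 -mh|G|\,\nu(z)\le2h|G| .
\]
That is, $\nu(z)\ge-2/m$. Since $m$ can be arbitrarily large, the proof is complete.
\end{proof}

\begin{cor}\label{cor:unit}
If $\rho$ is small, then a $p$-power of $a_\eta$ is a unit on the part of $\ov{\{\eta\}}$
which lies in the smooth locus of $\sX_s$.
\end{cor}
\begin{proof}
The cycle \eqref{eqn:cycle} has degree zero with respect to an ample line bundle on the
projective scheme $\sX_s$. It is effective by Proposition~\ref{prop:positive}. Hence it is
zero.
\end{proof}

\section{The wild inertia of a small cover}\label{sec:Const}
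We shall now show that a small cover has no wild ramification other than that of the
ground field. We begin with the generic points of the special fiber.

\subsection{Constancy at the generic points}\label{sec:Generic}

\begin{thm}\label{thm:constant}
If $\rho$ is small, then $\sA_\eta\subset\sW(k)$ for every generic point $\eta$ of $\sX_s$.
\end{thm}
\begin{proof}
Suppose that this fails for some $\eta$. All non-zero elements of $\sA_\eta+\sW(k)$ are
rigid, so they have leading terms.

We claim that each non-trivial coset of $\sW(k)$ in this group contains a character whose
coefficient is not in $\F$. Let $\chi\in H^1((K_\eta)_m)$ lie in the coset. If the
coefficient of $c(\chi)$ is in $\F$, then Lemma~\ref{lem:tot-ram}(2) provides
$\psi\in H^1(k_m)$ with $\slp(\chi-\psi)<\slp(\chi)$. The slopes which occur are positive
elements of $\frac1m\Z$, so this process stops. This proves the claim.

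Let $\chi_1,\ldots,\chi_u$ be such representatives of the non-trivial cosets, and let
$b_1,\ldots,b_u\notin\F$ be their coefficients. By \eqref{eqn:graded} and
Lemma~\ref{lem:tot-ram}(2), the coefficient of any non-zero element of $\sA_\eta+\sW(k)$
lies in the set
\begin{equation}\label{eqn:constant-0}
 \F^\times\cup(b_1+\F)\cup\cdots\cup(b_u+\F).
\end{equation}
Let $Z$ be the part of $\ov{\{\eta\}}$ in the smooth locus of $\sX_s$, and let $Z'$ be its
normalization in the finite extension generated by the $b_i$. We choose a closed point
$x\in Z'$ at which all the $b_i$ are regular. Then all functions in
\eqref{eqn:constant-0} are regular at $x$. After adding to $\chi_1$ a constant character
of the same slope, if necessary, we can assume that $b_1(x)=0$.

We choose a finite $\tau$-stable subgroup $\Psi\subset\sW(k)$ such that
$\chi_1\in\sA_\eta+\Psi$, and an integer $m$ with $\Psi\subset H^1(k_m)$. The extension
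$k'/k_m$ cut out by $\Psi$ is Galois over $k$. We consider the homomorphism
\[
 \rho'\colon\pi_1^\tm(X)\to G\times\Gal(k'/k).
\]
Its group of wild characters at any generic point $\eta'$ is $\sA_{\eta'}+\Psi$. Hence
$\rho'$ is small. Its function at $\eta$ is a product of functions from
\eqref{eqn:constant-0}, and $b_1$ is one of the factors. It therefore vanishes at $x$. This
contradicts Corollary~\ref{cor:unit}.
\end{proof}

\subsection{Passage to the group $W$}
From now on, $k$ is again a local field and $X$ is geometrically connected with a
semistable model. Replacing $k$ by the completion of $k^\nr$ does not change the wild
inertia groups $P_k$ and $P_\eta:=P_{K_\eta}$. We call a homomorphism from $\pi_1^\tm(X)$
to a finite group small if it is small after this base change. Note that $P_\eta\to P_k$
is surjective.

We shall use the following form of the logarithmic purity theorem of Fujiwara-Kato
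(cf. \cite[Thm.~7.6 and \S~4.7]{Illusie}).

\vskip .2cm
\noindent (P) {\sl Let $Y\to X$ be a finite \'etale cover which is tame at the generic
points of $\sX\setminus X$. Let $\ov x$ be a geometric point of $\sX_s$, with a chart
\eqref{eqn:chart}. Then $Y$ splits over
$X\times_\sX\Spec\sO^{\rm sh}_{\sX,\ov x}$ after one adjoins $m$-th roots of
$\pi,t_0,\ldots,t_{r'}$ for some $m$ prime to $p$.}
\vskip .2cm

\begin{thm}\label{thm:W}
A small homomorphism $\rho\colon\pi_1^\tm(X)\to G$ is trivial on $W_0$.
\end{thm}
\begin{proof}
By Theorem~\ref{thm:constant}, there is a finite Galois extension $k'/k$ such that each
$\rho|_{P_\eta}$ factors through the wild inertia subgroup $Q$ of $\Gal(k'/k)$. We replace
$G$ by the image of $\pi_1^\tm(X)$ in $G\times\Gal(k'/k)$. Let $Y\to X$ be the resulting
connected Galois cover, and let $\sY$ be the normalization of $\sX$ in $Y$. For each
component $E$ of the special fiber of $\sY$, the wild inertia group $Q_E\subset G$ maps
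isomorphically onto $Q$. It suffices to show that all the $Q_E$ coincide, for then
$\rho(W)=Q_E$ injects into $\Gal(k'/k)$.

Let $y$ be a closed point of $\sY$ with inertia group $I_y\subset G$. The cover
$Y\to X_{k'}$ is tame along the boundary of the semistable model $\sX\otimes\sO_{k'}$, so
(P) applies to it. The prime-to-$p$ roots of a uniformizer of $k'$ lie in $k'k^\tm$. Hence,
over the strict localization of $\sX$ at the image of $y$, the cover $Y$ is split by the
compositum of $k'k^\nr$ and a Kummer extension whose group $T$ has order prime to $p$. Thus
$I_y$ is a subquotient of $T\times\Gal(k'k^\nr/k^\nr)$. It follows that $I_y$ has a unique
Sylow $p$-subgroup, of order at most $|Q|$.

If $y\in E$, then $Q_E\subset I_y$, so $Q_E$ is this Sylow subgroup. Therefore $Q_E=Q_{E'}$
whenever $E$ and $E'$ meet. The special fiber of $\sY$ is connected, because $\sY$ is
connected and proper over the complete ring $\sO_k$. This finishes the proof.
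\end{proof}

\section{Proofs of the main results}\label{sec:End}
It remains to check that the representations of \S~\ref{sec:Intro} are small and to draw
the consequences. We end with examples which show that the hypotheses are needed.

\subsection{Proofs of Theorems~\ref{thm:Main-1} and~\ref{thm:Main-6}}
We identify $\Q_p/\Z_p$ with the group of $p$-power roots of unity in $\Lambda$. The group
$\rho(P_\eta)$ is finite, since the image of $\rho$ is finite or has an open pro-$\ell$
subgroup. Irreducible representations of a finite $p$-group over $\Lambda$ have $p$-power
dimension, and $n<p$. Hence $\rho|_{P_\eta}$ is a sum of $n$ characters. They are permuted
by $\tau$. Each of them, say $\chi$, is therefore fixed by $\tau^m$ for some $m\le n$, and
lies in $\bigoplus_{m'\mid m}\sW_{m'}(K_\eta)$.

In the situation of Theorem~\ref{thm:Main-1}, this gives $\chi\in\sS(K_\eta)$ at once. In
that of Theorem~\ref{thm:Main-6}, let $\chi$ be the class of $f$. Its component in
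$\sW_{m'}(K_\eta)$ is the class of $\epsilon f$ for an idempotent $\epsilon\in\F_p[\tau]$.
We have $\epsilon f\in(K_\eta)_{m'}$ and $v(\epsilon f)\ge v(f)>-p/m'$. So again
$\chi\in\sS(K_\eta)$. These characters generate the character group of $\rho(P_\eta)$.
Hence every finite quotient of $\rho$ is small, and (1) follows from
Theorem~\ref{thm:W}.

By (1), $\rho|_W$ is the pull-back of a representation $\sigma$ of $P_k$. It is a sum of
characters because $P_\eta\to P_k$ is surjective. The group $\pi_1^\tm(X)$ permutes the
eigenspaces of $W$ through its quotient $G_k$. We choose one eigenspace $V_i$ in each
orbit. Its stabilizer is $\pi_1^\tm(X_{k_i})$ for a finite tame extension $k_i/k$, and
$\rho=\bigoplus_i\Ind V_i$. The character of $P_k$ on $V_i$ is invariant under $G_{k_i}$.
It extends to a character $\psi_i$ of $G_{k_i}$, since $G_{k_i}/P_k$ has $p$-cohomological
dimension one. Then $\rho_i=\psi_i^{-1}\otimes V_i$ is trivial on $W$, which proves (2).
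The geometric fundamental group preserves each eigenspace, and this gives (3). \qed

\vskip .2cm

We note that $\rho$ becomes log tame over any finite extension $k'/k$ such that $\sigma$
is trivial on $P_{k'}$.

\subsection{Proofs of Corollaries~\ref{cor:Main-2} and~\ref{cor:Main-3}}
A closed point $x\in X$ extends to an $\sO_{k(x)}$-point of $\sX$. By (P), the image of
the inertia group of $k(x)$ in $\pi_1^{\log}(\sX)$ has order prime to $p$. Hence
$P_{k(x)}$ maps into $W$, where $\rho$ is given by $\sigma$. This proves
Corollary~\ref{cor:Main-2} in either characteristic.

In Corollary~\ref{cor:Main-3}, we have $p\neq3$ if $g>0$. We let $k_1$ be the field of
definition of the punctures and of the $3$-torsion of the Jacobian. Then
$[k_1:k]\le C(g,b)$, and the marked curve has stable reduction over $k_1$
(cf. \cite[Exp.~IX, Prop.~4.7]{SGA7}, \cite{DM} and \cite{Knudsen}). The stable marked
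model is a semistable model in our sense, and Theorem~\ref{thm:Main-1} applies over $k_1$.
\qed

\subsection{Proof of Theorem~\ref{thm:Main-4}}\label{sec:Fin}
Let $\eta\in\sX_s$ be the generic point below $Z$. Since $\pi$ is a uniformizer of
$K_\eta$, the inertia group of $K_\eta\ov k$ is $\Ker(P_\eta\to P_k)$. Hence $\rho$ is
unramified over $K_\eta\ov k$. It thus defines a representation $\rho_Z$ of the absolute
Galois group of the function field of $Z$.

We apply (P) over an extension of $k$ which makes $\rho$ log tame. Suppose that
$\{t_0=0\}$ is a branch of $Z$ in a chart. Over $\ov k$, the roots of $t_0$ are determined
by those of $t_1,\ldots,t_r$. Hence each finite quotient of $\rho_Z$ is split, \'etale
locally on this branch, by prime-to-$p$ roots of $t_1,\ldots,t_{r'}$. This shows that
$\rho_Z$ is a lisse sheaf on $Z^\circ$. It also shows that $\rho_Z$ is tame along the
normal crossings boundary of $Z^\circ$ in the normalization of $Z$, which is smooth and
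projective.

Let $Z$ be defined over $\F_q$. The Galois group of $K_\eta$ contains a lift of the
Frobenius of $\F_q$. Since $\rho$ is defined on this group, the isomorphism class of
$\rho_Z$ is fixed by Frobenius. Each irreducible constituent of $\rho_Z$ is therefore fixed
by the $n!$-th power of Frobenius. It descends to a geometrically irreducible tame Weil
sheaf of rank at most $n$ on $Z^\circ$ over $\F_{q^{n!}}$. By Deligne's finiteness theorem
\cite{EK}, there are only finitely many such sheaves up to twist. \qed

\subsection{Proof of Theorem~\ref{thm:Main-5}}
Restriction to the special fiber identifies the finite \'etale covers of
$\sX\setminus\sD$ with the tame covers of $X_s$, and likewise over every finite extension
of $k$ (cf. \cite[Exp.~XIII, \S~2]{SGA1} and \cite[App.~A]{LO}). This defines the
specialization map ${\rm sp}\colon\pi_1(X)\to\pi_1^\tm(X_s)$. It is surjective, and so is
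its restriction to the geometric fundamental groups. Hence ${\rm sp}^*$ defines a map
$L_n(X_s)\to L_n(X)$, which is injective by Schur's lemma.

Let $\rho$ represent an element of $L_n(X)$. Each finite quotient of $\rho$ becomes tame
along the special fiber over a finite extension of $k$. By Abhyankar's lemma, it becomes
unramified there over a further extension $k'$. By Zariski-Nagata purity, it then extends
to $(\sX\setminus\sD)\otimes\sO_{k'}$. Hence the geometric restriction of $\rho$ is the
pull-back of an irreducible tame lisse sheaf on the geometric special fiber. This sheaf is
fixed by Frobenius. It therefore descends to a lisse sheaf $\sF$ on $X_s$ whose determinant
has finite order \cite[\S~1.3]{Weil-II}. By Schur's lemma, $\rho$ is a twist of
${\rm sp}^*\sF$ by a character of $G_k$. This proves (1).

The set $L_n(X_s)$ is finite by \cite{EK}. Companions exist by \cite{Lafforgue} and
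\cite{Drinfeld}. They preserve geometric irreducibility, and they preserve tameness because
this can be tested on curves, where \cite[Thm.~9.8]{Deligne-const} applies. This proves
(2). Part (3) is the description of $L_n(X_s)$ given by Lafforgue's correspondence
\cite{Lafforgue} and its compatibility with the local correspondence. \qed

\subsection{Proof of Theorem~\ref{thm:Main-7}}
Let $\rho\colon\pi_1(X)\to G$ classify the torsor and let $P=\rho(P_\eta)$. We can assume
that $P\subset S$, so $P$ is abelian. Let $g\in N_G(P)$ be the image of a lift of $\tau$.
Both $S$ and $gSg^{-1}$ are Sylow subgroups of $C_G(P)$. Hence $g\in C_G(P)N_G(S)$, and
$\tau$ acts on $P$ with order at most $m(G)$. By \eqref{eqn:decomp}, $\rho$ is small.
Theorem~\ref{thm:W} shows that it becomes log tame over a finite extension of $k$. The
torsor then extends by \cite[Thm.~7.6]{Illusie}. \qed

\subsection{Sharpness of the bounds}\label{sec:Ex}
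If $\rho$ has finite image and is trivial on $W_0$, then (P) shows that its geometric
local monodromy along $\sD_k$ has order prime to $p$.

\begin{exm}
Let $n$ divide $p-1$ and let $k\subset\Q_p(\mu_p)$ be the subfield of index $n$. Then
$ne=p-1$. Let $X=\G_m$ and let $\rho$ be induced from the Kummer character of order $p$ on
$X_{\Q_p(\mu_p)}$. It has rank $n$ and its local monodromy at the origin has order $p$.
Hence it is not trivial on $W_0$.
\end{exm}

\begin{exm}
Let $p\ge5$, let $k$ be the quadratic subfield of $\Q_p(\mu_p)$, and let
$X=\mathbb{P}^1\setminus\{0,1,\infty\}$. The $p$-torsion of the Legendre family gives a
homomorphism from $\pi_1(X)$ to the group $\F_p^\times\cdot SL_2(\F_p)$ of matrices with
square determinant. Its geometric image is $SL_2(\F_p)$. An irreducible representation of
$SL_2(\F_p)$ of dimension $n=(p-1)/2$ extends to the larger group. We obtain a
geometrically irreducible local system with $ne=p-1$ whose local monodromy at the origin
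has order divisible by $p$. Thus Theorem~\ref{thm:Main-1}(3) and
Theorem~\ref{thm:Main-5}(1) also fail at the boundary.
\end{exm}

\begin{exm}
Let $\Char(k)=p$ and let $X$ be an ordinary elliptic curve with good supersingular
reduction. After enlarging $k$, the Verschiebung isogeny is an \'etale $\Z/p$-cover of $X$.
Its reduction is inseparable over every extension of $k$. Hence a condition on the slopes
is needed in Theorem~\ref{thm:Main-6}, already in rank one.
\end{exm}

\end{document}
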